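\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\Th}{{\bf Theorem.} }
\newcommand{\Lm}{{\bf Lemma.} }
\newcommand{\Prop}{{\bf Proposition.} }
\newcommand{\Def}{{\bf Definition.} }
\newcommand{\Pf}{{\bf Proof.} }
\newcommand{\Co}{{\bf Corollary.} }
\newcommand{\sq}{$\square$}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fn}{{\mathfrak n}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\ba}{{\bf a}}
\newcommand{\ta}{\tilde{\bf a}}
\newcommand{\cb}{{\bf b}}
\newcommand{\bn}{{\bf n}}
\newcommand{\bu}{{\bf u}}
\newcommand{\bz}{{\bf z}}
\newcommand{\bB}{{\bf B}}
\newcommand{\bU}{{\bf U}}
\newcommand{\bO}{{\mathbb O}}
\newcommand{\BC}{{\mathbb C}}
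\newcommand{\BQ}{{\mathbb Q}}
\newcommand{\BR}{{\mathbb R}}
\newcommand{\BZ}{{\mathbb Z}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ca}{\check{\alpha}}
\newcommand{\cbe}{\check{\beta}}

\begin{document}
\title[Support varieties of tilting modules]{Support varieties of tilting
modules in good characteristic and at small roots of unity.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}
Let $G$ be a simply connected simple algebraic group with Coxeter number
$h$. Consider either the representations of $G$ in characteristic $l$, or
those of the corresponding quantum group at a root of unity of odd order
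$l$. Let $\bu$ be the restricted enveloping algebra, respectively the small
quantum group. The cohomology of $\bu$ attaches to any module $M$ its {\em
support variety} $|\bu|_M$, a closed union of orbits in the nilpotent cone
$\cN$. A dominant weight $\lambda$ determines an indecomposable tilting
module $Q(\lambda)$. It also determines a two-sided cell in the affine Weyl
group and hence, by Lusztig's bijection, a nilpotent orbit $\bO_\lambda$,
see \ref{cells}. J.Humphreys conjectured in \cite{H} that in characteristic
$l\ge h$
$$
|\bu|_{Q(\lambda)}=\overline{\bO}_\lambda. \eqno(*)
$$

For quantum groups with $l>h$ the equality $(*)$ was proved by V.Ostrik in
type $A$, see \cite{O1}, and by R.Bezrukavnikov in all types, see \cite{Be}.
In positive characteristic it was proved by W.Hardesty for type $A$ and
$l>h$, see \cite{Ha}, and by P.Achar, W.Hardesty and S.Riche for $l$ larger
than an unknown bound depending on $G$, see \cite{AHR}. B.Cooper computed
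the support varieties for $GL_n$ in characteristic 2, see \cite{C}. For
$l>h$ Achar and Hardesty proved a relative version of $(*)$, which describes
the support of $H^\bullet(\bu,Q(\lambda))$, see \cite{AH2}. The original
conjecture was left open there; see also the survey \cite{AR2}.

Our first main result (Theorem \ref{main}) is that $(*)$ holds for all types
and all $\lambda$ {\em in every good characteristic}, and for quantum groups
{\em at every odd order} $l>1$ (prime to 3 in type $G_2$). A prime $l\ge h$
is good, so this proves Humphreys' Conjecture. It also removes the
inequality between $l$ and $h$ in both settings. Bad primes and roots of
unity of even order are not treated.

Ostrik proved that if $|\bu|_M$ has codimension $2a$ in $\cN$ then $\dim M$,
multiplied by the denominator of Weyl's formula, is divisible by $l^a$, see
\cite{O1}, Theorem 4.1. Our second main result (Theorem \ref{char}) replaces
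this necessary condition by an exact one: it describes the group generated
by the characters of all modules with support in a given closed set. As an
application we show that in characteristic $l>h$ the dimension of
$Q(\lambda)$ is divisible by $l^a$, where $2a$ is the codimension of
$\bO_\lambda$, and that this exponent is attained in every cell.

The proof takes place mostly on the Springer resolution. Its main input is
the theorem of Achar and Hardesty on a co-$t$-structure for $\cN$, see
\ref{AH}. We use it to show that a complex on the Springer resolution with
given support is built from silting objects with no larger support. So the
supports of silting objects can be read off from the Grothendieck group, and
therefore do not depend on the characteristic. We then construct, for all
$l$, functors which take silting objects to tilting modules. The answer is
finally identified by means of Bezrukavnikov's theorem for one large $l$.

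Several of our tools are borrowed. The standard and costandard objects of
Section 4 are Bezrukavnikov's exotic sheaves \cite{Be}, moved by the braid
group action of \cite{BMR} and \cite{Ri}. The silting objects come from
\cite{AHR} and \cite{AH1}, and lifting them to characteristic zero is an
idea of \cite{AHR}. The argument in \ref{sil} is of a kind familiar from
silting reduction \cite{IY}. The construction in Section 5, including the
use of the Steinberg module, is modelled on the formality theorems of
\cite{ABG} and \cite{AR1}, which assume $l>h$. The lower bound in Section 6
refines the Euler characteristic argument of \cite{O1} and \cite{NPV}.

\section{Preliminaries.}

\subsection{}
\label{cases}
We consider two cases simultaneously. In the {\em modular case} $l$ is a
good prime for $G$ and $k=\overline{\mathbb F}_l$ (further extension of $k$
changes nothing). In the {\em quantum case} $k=\BC$ and $l>1$ is an odd
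integer, prime to 3 in type $G_2$.

Let $T\subset B\subset G$ be a maximal torus and a Borel subgroup over $k$.
Let $\fg$ be the Lie algebra of $G$ and $\fn$ the nilpotent radical of the
Lie algebra of $B$. The weights of $\fn$ are the negative roots. We put
$N=\dim\fn$. The symbols $X,X_+,R_+,W,\rho,\le$ have their usual meaning,
and $\hgt$ is the linear function equal to 1 on the simple roots. Fix a
$W$-invariant scalar product on $X_\BR$, with norm $|\cdot|$. For
$y\in X_\BR$ let $d(y)$ be the number of $\beta\in R_+$ with
$\la y,\cbe\ra<0$. We set
$$
D=\prod_{\beta\in R_+}(1-e^\beta)\in\BZ[X].
$$

\subsection{}
\label{hopf}
Let $\bU$ be the algebra of distributions of $G$, respectively Lusztig's
quantum group at a primitive $l$-th root of unity $\xi$. Let $\bB\subset\bU$
be the Borel subalgebra. Let $\bu\supset\cb\supset\bn$ be the restricted
enveloping algebra (respectively the small quantum group), its Borel
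subalgebra, and the nilpotent part of the latter. Modules over $\bU$ and
$\bB$ are graded by $X$ and are of type {\bf 1}. They are finite dimensional
unless the context says otherwise. We write $D^b(\bU)$, $D^b(\bB)$ for their
derived categories and $\Hom^n$ for morphisms of degree $n$. Recall that
$\Hom^\bullet_\bB(k_\gamma,k_{\gamma'})=0$ unless $\gamma\ge\gamma'$.

The Frobenius pull-back of a $G$- or $B$-module $E$ is denoted by $E^{[1]}$.
Its weights are those of $E$ multiplied by $l$. In the quantum case we use
the coproduct $F_i\mapsto F_i\otimes1+K_i^{-1}\otimes F_i$. The flip
$M\otimes E^{[1]}\to E^{[1]}\otimes M$ is a map of modules in both cases.

Let $\Sigma$ be the Steinberg module tensored with $k_{(l-1)\rho}$. This
$\bB$-module is injective over $\cb$, and $\Sigma^{\bn}$ is its
one-dimensional zero weight space.

\subsection{}
\label{ind}
We write $\Ind$ for induction from $\bB$ to $\bU$. For $\lambda\in X_+$ let
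$V(\lambda)$, $H^0(\lambda)$, $L(\lambda)$, $Q(\lambda)$ be the Weyl,
induced, simple and indecomposable tilting modules. The following facts hold
for all $l$, see \cite{J}, II.4, II.6, II.E, and \cite{APW}, \cite{An}.

(i) An object $M\in D^b(\bU)$ is a tilting module (in degree 0) if and only
if $\Hom^n(V(\lambda),M)=\Hom^n(M,H^0(\lambda))=0$ for all $\lambda\in X_+$
and $n>0$.

(ii) (Serre duality) For $M\in D^b(\bB)$ and a $\bU$-module $L$ we have
$\Hom^n_\bU(R\Ind M,L)=\Hom^{n+N}_\bB(M,L\otimes k_{-2\rho})$.

(iii) Let $\gamma\in X$ and let $\gamma^++\rho$ be the dominant
$W$-conjugate of $\gamma+\rho$. All composition factors $L(\kappa)$ of
$R^\bullet\Ind k_\gamma$ satisfy $\kappa\le\gamma^+$. If $\gamma^+\in X_+$
then $L(\gamma^+)$ occurs exactly once, in degree $d(\gamma+\rho)$.

The spaces $\Hom^\bullet(V(\lambda),L(\kappa))$ and
$\Hom^\bullet(L(\kappa),H^0(\lambda))$ vanish unless $\lambda\le\kappa$, and
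they are $k$ for $\lambda=\kappa$. So (iii) implies

(iv) Let $|\gamma+\rho|\le|\lambda+\rho|$ and
$M=R\Ind k_\gamma[d(\gamma+\rho)]$. Then both $\Hom^\bullet(V(\lambda),M)$
and $\Hom^\bullet(M,H^0(\lambda))$ are $k$, in degree 0, if
$\gamma^+=\lambda$, and vanish otherwise.

\subsection{}
\label{orb}
The nilpotent orbits over $k$ and over $\BC$ are labelled by the same
weighted Dynkin diagrams and have the same closure order, see \cite{Pr},
\cite{Sp}. We use this to identify closed $G$-stable subsets of $\cN$ over
the two fields. The letter $Z$ always denotes such a subset. The closure of
an orbit is the image of the proper map $G\times_P\fg_{\ge2}\to\fg$ attached
to its diagram, and this map is defined over $\BZ$. Hence an orbit closure
in characteristic zero specializes, as a set, to the orbit closure with the
same label over $k$.

\subsection{}
\label{cells}
The {\em alcoves} are the components of the complement in $X_\BR$ of the
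hyperplanes $\la\cdot,\cbe\ra=m$, $m\in\BZ$. The affine Weyl group permutes
them simply transitively, and we identify its unit with the alcove $A_0$
given by $0<\la\cdot,\cbe\ra<1$, $\beta\in R_+$. So each alcove $A$ lies in
a two-sided cell, and Lusztig's bijection \cite{Lu} attaches to it a
nilpotent orbit $\bO_A$.

For $\lambda\in X_+$ let $A_\lambda$ be the alcove containing
$(\lambda+\rho)/l+t\rho$ for small $t>0$. In the usual terminology,
$\lambda$ lies in the lower closure of this alcove. We put
$\bO_\lambda=\bO_{A_\lambda}$.

\section{Support varieties.}
Here we recall the definition of support varieties in a form which is valid
for small $l$.

\subsection{}
\label{DK}
In the modular case let $\ba=U(\fn)$ and let $\bz$ be its $l$-center. In the
quantum case let $\ba$ be the De Concini--Kac algebra generated by the
$F_i$, and let $\bz$ be generated by the $l$-th powers of the root vectors.
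Let $\bz_+$ be the augmentation ideal. We need three facts.

(a) $\bz$ is a central polynomial subalgebra, $\ba$ is free over $\bz$, and
$\ba/\bz_+\ba=\bn$.

(b) $\ba$ has a filtration whose associated graded algebra is a (skew)
polynomial algebra in the root vectors. Hence for a $\bB$-module $V$ the
space $\Ext^\bullet_\ba(k,V)$ is finite dimensional, its weights are among
those of $V\otimes\Lambda^\bullet\fn^*$, and its Euler characteristic is
$\ch V\cdot D$. The weights of $\Ext^\bullet_\ba(V,k)$ are among those of
$V^*\otimes\Lambda^\bullet\fn^*$.

(c) The adjoint action makes $\ba$ a $\bB$-module algebra (not necessarily
locally finite). It preserves $\bz$, the algebra $\cb$ acts trivially on
$\bz$, and $\bz_+/\bz_+^2\cong\fn^{[1]}$.

In the modular case this is classical. In the quantum case see \cite{DK} and
\cite{GK} for (a), (b), and \cite{ABG}, \S2.9, \cite{BNPP}, \S2.7 for (c).
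Let us recall why (c) does not depend on the size of $l$. The operator
$\operatorname{ad}F_i^{(s)}$ takes each $F_j$ to the De Concini--Kac form,
by the Serre relations if $j\ne i$ and by direct calculation if $j=i$. So it
acts on $\ba$. For $z\in\bz$ of weight in $lX$ we have
$\operatorname{ad}F_i(z)=0$, while $\operatorname{ad}F_i^{(l)}(z)$ is
$[F_i^{(l)},z]$ plus a multiple of $F_i^lz$; this lies in $\bz$ by
\cite{DKP}. Finally, lift $z\in\bz_+$ to the augmentation ideal of the De
Concini--Kac form with generic parameter, divide by $[l]!$, specialize at
$\xi$ in Lusztig's form and apply the Frobenius map. This gives an
equivariant map $\bz_+/\bz_+^2\to U(\fn)$ which takes the $l$-th powers of
root vectors to nonzero root vectors.

\subsection{}
\label{def}
Let $S=k[\fn]$, graded so that $\fn^*$ has degree 2. The transgression for
the central extension $\bz\to\ba\to\bn$ gives a $B$-equivariant homomorphism
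$S\to H^\bullet(\cb,k)\subset H^\bullet(\bn,k)$ with central image. For a
$\bU$-module $L$ and $M\in D^b(\bB)$ there is a spectral sequence
\begin{equation}
\label{ss}
R^i\Ind_B^G\Ext^j_\cb(L,M)\Longrightarrow\Ext^{i+j}_\bu(L,R\Ind M),
\end{equation}
compatible with the action of $H^\bullet(\bu,k)$, see \cite{J}, I.6.12 and
\cite{O1}, 5.7.

There is a $G$-equivariant homomorphism $k[\fg]\to H^{ev}(\bu,k)$ which
restricts to the above one on $\cb$. In the modular case it is the usual
one, see \cite{FP}. In the quantum case $H^1(\cb,k)=0$, since no simple root
lies in $lX$. So (\ref{ss}) gives $H^2(\bu,k)=\Ind_B^GH^2(\cb,k)$, and the
homomorphism is generated by $\fg^*\to\Ind_B^G\fn^*\to H^2(\bu,k)$.

\Def {\em For a $\bU$-module $M$ the support variety $|\bu|_M\subset\fg$ is
the zero set of the kernel of $k[\fg]\to\Ext^\bullet_\bu(M,M)$. For
$M\in D^b(\bB)$ the variety $|\cb|_M\subset\fn$ is the zero set of the
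kernel of $S\to\Ext^\bullet_\cb(M,M)$.}

In the modular case, and in the quantum case with $l>h$, this is the usual
support variety. In general it is the image in $\fg$ of the support over
$H^{ev}(\bu,k)$. The set $|\bu|_M$ is $G$-stable, and by restriction
$|\cb|_M\subset|\bu|_M$. Tensoring $M$ with a character does not change
$|\cb|_M$.

\subsection{}
\label{est}
\Lm (cf. \cite{O1}, \S5, \cite{NPV}) {\em Let $M\in D^b(\bB)$ and
$|\cb|_M\subset Z$. If a $\bU$-module $L$ is a direct summand of $R\Ind M$
then $|\bu|_L\subset Z$.}

\Pf Some power of the ideal of $Z$ in $k[\fg]$ kills
$\Ext^\bullet_\cb(L,M)$. This power is $G$-stable, so it kills the second
page of (\ref{ss}). That page has at most $N+1$ nonzero columns. Hence a
higher power kills the limit, which contains $\Ext^\bullet_\bu(L,L)$. \sq

Taking $M=L$ we see that $|\bu|_L\subset\cN$.

\subsection{}
\label{Bez}
The following result is due to Bezrukavnikov \cite{Be}. For the passage from
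$H^\bullet(\bu,Q(\lambda))$ to $\Ext^\bullet_\bu(Q(\lambda),Q(\lambda))$ see
\cite{AHR}.

\Th {\em In the quantum case let $l>h$ be prime and let $\lambda\in X_+$ be
such that $(\lambda+\rho)/l$ lies in an alcove $A$. Then
$|\bu|_{Q(\lambda)}=\overline{\bO}_A$.}

\section{Sheaves on the Springer resolution.}
In this section we attach to every alcove a closed subset of $\cN$. We
characterize it in terms of the Grothendieck group and show that it does not
depend on $k$.

\subsection{}
\label{D}
Let $\cD$ be the bounded derived category of finitely generated graded
$B$-equivariant $S$-modules. Equivalently, these are the
$G\times{\mathbb G}_m$-equivariant coherent sheaves on $G\times_B\fn$. Cones
of natural transformations are taken in the standard dg enhancement.

We always use the {\em total degree}. That is, $\Hom^n(\cF,\cG)$ is the sum
of the components of $\Ext^i(\cF,\cG)$ of internal degree $j$ with $i+j=n$.
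Let $\{1\}$ be the shift which raises one of the two degrees by 1 and lowers
the other by 1. We do not distinguish $\cF$ from $\cF\{m\}$. An object is
{\em built from} a family of objects if it is obtained from members of the
family by finitely many extensions.

The line bundles $\cO(\mu)=S\otimes k_\mu$ generate $\cD$. The space
\begin{equation}
\label{line}
\Hom^\bullet(\cO(\nu),\cO(\mu))=H^\bullet(B,S\otimes k_{\mu-\nu})
\end{equation}
is finite dimensional, is zero unless $\nu\ge\mu$, and is $k$ if $\nu=\mu$.

Let $\cD_Z\subset\cD$ consist of the objects supported on $Z\cap\fn$. Let
$\Hom^\bullet_Z$ denote the Ext groups with supports in $Z\cap\fn$, again in
total degree. Thus $\Hom^\bullet_Z(\cF,\cG)$ is the direct limit of
$\Hom^\bullet(\cF,\cG')$ over the morphisms $\cG'\to\cG$ with
$\cG'\in\cD_Z$, and there is an exact sequence
\begin{equation}
\label{loc}
\Hom^n(\cF,\cG)\to\Hom^n_{\cD/\cD_Z}(\cF,\cG)\to\Hom^{n+1}_Z(\cF,\cG).
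\end{equation}

The class $[\cF]\in\BZ[X]$ of an object is its Euler characteristic (for the
total degree) multiplied by $D$. So $[\cO(\mu)]=e^\mu$. The classes of the
objects of $\cD_Z$ form an ideal $I_Z\subset\BZ[X]$.

\subsection{}
\label{AH}
For $\mu\in X_+$ let $\delta(\mu)$ be the number of positive roots not
orthogonal to $\mu$.

\Th (Achar--Hardesty) {\em For $\mu\in X_+$ and $n>-\delta(\mu)$ we have
$\Hom^n_Z(\cO,\cO(\mu))=0$.}

Let us explain how this is contained in \cite{AH1}, \cite{AH2}. Suppose that
the characteristic is zero or very good, and let $\pi$ be the Springer map.
In \cite{AH1} the derived category of $G\times{\mathbb G}_m$-equivariant
coherent sheaves on $\cN$ is given a bounded co-$t$-structure stable under
$\{1\}$. Its heart contains $\cO_\cN$. Its nonpositive part contains the
proper costandard sheaves, which in our conventions are the objects
$\pi_*\cO(\mu)[-\delta(\mu)]$, $\mu\in X_+$. By \cite{AH2}, \S\S5--7, every
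indecomposable tilting vector bundle on an orbit extends to an object of the
heart supported on the closure of this orbit.

For the orbits in $Z$ these objects generate the category of complexes
supported on $Z$. So the co-$t$-structure restricts to this category.
Therefore any morphism from a complex supported on $Z$ to
$\pi_*\cO(\mu)[-\delta(\mu)]$ factors through a nonpositive complex
supported on $Z$. The latter receives no morphisms of positive degree from
$\cO_\cN$, and the Theorem follows.

If the characteristic is good but not very good then $G$ is a special linear
group. The cited results apply to the general linear group, and the Theorem
for $G$ follows by summing over twists by powers of the determinant.

\subsection{}
\label{refl}
Let $\alpha$ be a simple root, $s=s_\alpha$, and let $P\supset B$ be the
corresponding minimal parabolic subgroup. The algebra $S_\alpha$ of functions
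on the nilpotent radical of its Lie algebra is the quotient of $S$ by a
linear function of weight $\alpha$. So $S_\alpha\otimes k_\mu$ is built from
$\cO(\mu)$ and $\cO(\mu+\alpha)[-1]$. Consider the functors
$$
\Pi\cF=R\Ind_B^P\bigl((S_\alpha\otimes^L_S\cF)\otimes k_{-\rho}\bigr),
\qquad \Pi^*\cG=\cG\otimes k_{\rho-\alpha}[1]
$$
between $\cD$ and the derived category of graded $P$-equivariant
$S_\alpha$-modules. By duality for a divisor and for
$P/B={\mathbb P}^1$, the functor $\Pi^*$ is both left and right adjoint to
$\Pi$ (up to $\{m\}$). Put $\Xi=\Pi^*\Pi$ and define
$\Theta=\Theta_\alpha$ and $\Theta'$ by the triangles of counit and unit
\begin{equation}
\label{tri}
\Theta\to\Xi\to\operatorname{id},\qquad
\operatorname{id}\to\Xi\to\Theta'.
\end{equation}
All these functors preserve the subcategories $\cD_Z$. By an {\em inner
term} we mean a shift of $\cO(\nu)$, where $\nu$ lies strictly between $\mu$
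and $s\mu$ on the $\alpha$-string.

\Lm {\em The functors $\Theta$ and $\Theta'$ are inverse equivalences. Let
$n=\la\mu,\ca\ra$.}

(i) {\em If $n=0$ then $\Theta\cO(\mu)=\cO(\mu)[-1]$.}

(ii) {\em If $n>0$ then $\Theta\cO(\mu)$ is built from one copy of
$\cO(s\mu)[1]$ and inner terms.}

(iii) {\em If $n<0$ then $\Theta\cO(\mu)$ is built from one copy each of
$\cO(s\mu)[-1]$, $\cO(\mu)$, $\cO(\mu)[-1]$, and inner terms.}

\Pf If $n=0$ then $\Pi\cO(\mu)=0$. If $n<0$ then $\Xi\cO(\mu)$ is built from
$S_\alpha\otimes k_{\mu+j\alpha}$, $0\le j<|n|$, which gives (iii). If $n>0$
then $\Xi\cO(\mu)$ is built from $S_\alpha\otimes k_{\mu-j\alpha}[1]$,
$1\le j\le n$. The counit is the projection to the term $j=1$ followed by
the connecting morphism $S_\alpha\otimes k_{\mu-\alpha}[1]\to\cO(\mu)$. The
latter has fiber $\cO(\mu-\alpha)[1]$, and (ii) follows.

The invertibility is known (see \cite{Ri}); here is a proof in any
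characteristic. The functor $\Theta$ is left adjoint to $\Theta'$, and both
commute with tensoring by $P$-modules $E$. The objects $E\otimes\cO(\mu)$
with $n\in\{0,-1\}$ generate $\cD$, and so do those with $n\in\{0,1\}$. For
$n=0$ we have $\Theta'\cO(\mu)=\cO(\mu)[1]$. For $n=-1$ the unit is the
projection $\cO(\mu)\to S_\alpha\otimes k_\mu$, so
$\Theta'\cO(\mu)=\cO(s\mu)[-1]$. In both cases
$\Theta\Theta'\cO(\mu)\cong\cO(\mu)$. The adjunction morphism is nonzero,
hence invertible by (\ref{line}). So $\Theta'$ is fully faithful, and its
image generates $\cD$. \sq

\subsection{}
\label{Phi}
Let $\epsilon$ be a positive infinitesimal. A {\em generic point} is an
expression $x=x_0+\epsilon b$ with $x_0,b\in X_\BR$, where $b$ is not
orthogonal to any nonzero element of $X$. It lies in a well-defined alcove.
The groups $W$ and $X$ act on generic points. Write $\nu<_x\mu$ if
$|\nu+x|^2<|\mu+x|^2$. This is a total order on $X$ with finite initial
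segments. The number $|\mu+x_0|$ is called the {\em level} of $\mu$. We put
$$
\cO^x_\mu=\cO(\mu)[d(\mu+x)].
$$
Note that $\cO^x_\mu\otimes k_\eta=\cO^{x-\eta}_{\mu+\eta}$.

\Lm {\em There is an autoequivalence $\Phi$ of $\cD$ with the following
properties. It preserves each $\cD_Z$ and depends only on the simple root
$\alpha$ and the integer part $m$ of $\la x,\ca\ra$. For $m=0$ it is
$\Theta_\alpha$.}

(i) {\em $\Phi\,\cO^{sx}_{s\mu}$ is built from one copy of $\cO^x_\mu$ and
shifts of $\cO^x_\nu$ with $\nu<_x\mu$.}

(ii) {\em Suppose $\la b,\ca\ra>0$ and put $y_0=\mu+x_0$. Then these $\nu$
have smaller level than $\mu$, with one exception. If $\la y_0,\ca\ra$ is a
positive integer, there are two terms with $\nu+x_0=sy_0$. For $y_0$ regular
with respect to $W$ they are $\cO^x_\nu$ and $\cO^x_\nu[-1]$.}

\Pf Put $\Phi\cF=\Theta(\cF\otimes k_{ms\rho})\otimes k_{-m\rho}$. This
reduces us to the case $m=0$. Then $t=\la x,\ca\ra$ lies between 0 and 1.
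Let $n=\la\mu,\ca\ra$. We have $d(s\mu+sx)=d(\mu+x)+1$ for $n\ge0$ and
$d(s\mu+sx)=d(\mu+x)-1$ for $n<0$. So by Lemma \ref{refl}, applied to
$s\mu$, the term $\cO(\mu)$ appears with the required shift.

Weights $\nu$ on one $\alpha$-string are ordered by $|\la\nu,\ca\ra+t|$. For
$\nu=\mu$ this number is $|n+t|$. For inner terms it is at most $|n|-2+t$,
which is smaller. The only other terms have $n>0$ and $\nu=s\mu$, and there
the number is $n-t$. This proves (i).

In (ii) we have $0\le t_0<1$, where $t_0=\la x_0,\ca\ra$. All the
inequalities stay strict when $t$ is replaced by $t_0$, except that
$n-t_0=n+t_0$ for $t_0=0$. In that case $s\mu+x_0=sy_0$. If $y_0$ is regular
then $d(s\mu+x)=d(s\mu+sx)$, so the two terms are as stated. \sq

\subsection{}
\label{std}
Let $\cD^x_{<\mu}$ be the triangulated subcategory generated by the
$\cO(\nu)$ with $\nu<_x\mu$. By Lemma \ref{Phi} (i), $\Phi$ maps
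$\cD^{sx}_{<s\mu}$ onto $\cD^x_{<\mu}$.

\Lm {\em There are unique objects $\Delta^x_\mu$ and $\nabla^x_\mu$,
isomorphic to $\cO^x_\mu$ modulo $\cD^x_{<\mu}$, such that
$\Hom^\bullet(\Delta^x_\mu,\cD^x_{<\mu})=
\Hom^\bullet(\cD^x_{<\mu},\nabla^x_\mu)=0$. The space
$\Hom^\bullet(\Delta^x_\mu,\nabla^x_\nu)$ is $k$, in degree $0$, for
$\mu=\nu$, and is zero otherwise.}

\Pf Uniqueness is clear. It implies that the objects, once they exist, are
compatible with tensoring by characters, and that
\begin{equation}
\label{move}
\Phi\nabla^{sx}_{s\mu}=\nabla^x_\mu,\qquad
\Phi\Delta^{sx}_{s\mu}=\Delta^x_\mu.
\end{equation}
Put $y=\mu+x$. If $y$ is dominant then $\nu\ge\mu$ implies $\nu\ge_x\mu$, so
by (\ref{line}) we can take $\nabla^x_\mu=\cO^x_\mu$. Similarly
$\Delta^x_\mu=\cO^x_\mu$ if $y$ is antidominant. The general case follows by
applying the functors $\Phi$. The last assertion is clear for $\mu\ne\nu$.
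For $\mu=\nu$ we may assume that $y$ is dominant, and then it follows from
(\ref{line}). \sq

We need the explicit form of this construction. Let $w=s_r\cdots s_1$ be a
reduced word such that $wy$ is dominant, and let $\alpha_i$ be the simple
root of $s_i$. Then
\begin{equation}
\label{word}
\nabla^x_\mu=\Phi_1\cdots\Phi_r\,\cO^{wx}_{w\mu}.
\end{equation}
Here $\Phi_i$ is attached to $\alpha_i$ and the integer part of
$\la x,\cbe_i\ra$, where $\beta_i=s_1\cdots s_{i-1}\alpha_i$ runs through
the positive roots with $\la y,\cbe_i\ra<0$. The same formula gives
$\Delta^x_\mu$ if $wy$ is antidominant; then the $\beta_i$ are the positive
roots with $\la y,\cbe_i\ra>0$. We obtain

\Co {\em Fix $\mu$. The object $\nabla^x_\mu$ depends only on the set of
$\beta\in R_+$ with $\la y,\cbe\ra<0$ and on the integer parts of these
numbers. The same holds for $\Delta^x_\mu$ and the roots with
$\la y,\cbe\ra>0$. In particular both objects depend only on the alcove of
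$x$.}

\subsection{}
\label{lev}
\Lm {\em Suppose that $b$ is dominant, and put $y_0=\mu+x_0$.}

(i) {\em $\nabla^x_\mu$ is built from $\cO^x_\mu$ and shifts of line bundles
of smaller level.}

(ii) {\em $\Delta^x_\mu$ is built from shifts of line bundles of smaller
level and objects $\cO^x_\nu[n]$ with $\nu+x_0\in Wy_0$. If $y_0$ is regular
then $n\le0$.}

\Pf We have $\la b,\cbe_i\ra>0$, so Lemma \ref{Phi} (ii) applies to each
factor in (\ref{word}). This gives (ii). For $\nabla^x_\mu$ we have
$\la y_0,\cbe_i\ra\le0$, so the exception never occurs for the leading
term. \sq

\subsection{}
\label{van}
\Prop {\em We have $\Hom^n_Z(\Delta^x_\mu,\nabla^x_\nu)=0$ for all $n>0$.}

\Pf Consider this assertion for fixed $\mu$ and $x$ and all $\nu$. By
\ref{std} it depends only on the $W$-orbit of the alcove of $y=\mu+x$. We
use induction on the number of hyperplanes $\la\cdot,\cbe\ra=m$, $m\ne0$,
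which separate $y$ from the origin.

If there are none, we may assume that $\mu=0$ and $x\in A_0$. Then all the
functors $\Phi_i$ in (\ref{word}) are of the form $\Theta_\alpha$. Since
$\Theta_\alpha\cO=\cO[-1]$, we get $\Delta^x_0=\cO$ and
$$
\Hom^n_Z(\cO,\nabla^x_\nu)=\Hom^{n-r}_Z(\cO,\cO(\nu^+)).
$$
Here $\nu^+$ is the dominant conjugate of $\nu$ and $r=d(\nu+x)=d(\nu)$.
Since $r\le\delta(\nu^+)$, this space vanishes for $n>0$ by Theorem
\ref{AH}.

Otherwise one of the separating hyperplanes is a wall of the alcove of $y$.
After applying $W$ we may assume that it is $\la\cdot,\ca\ra=m$ with
$\alpha$ simple and $m>0$. After a translation we may assume that
$\la\mu,\ca\ra=m$. Then $0<\la x,\ca\ra<1$, and the alcoves of $x$ and $sx$
are separated only by their common wall $\la\cdot,\ca\ra=0$. We may also
move $x$ within its alcove so that $x_0$ is a very general point of this
wall. Then two weights have the same level only if they are equal or
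exchanged by $s$.

Write $\Delta_\nu,\nabla_\nu$ for the objects attached to $x$, and
$\Delta'_\nu,\nabla'_\nu$ for those attached to $sx$. We claim that each
$\nabla'_\nu$ is built from objects $\nabla_\eta[j]$ with $j\ge0$.

If $\la\nu,\ca\ra>0$ then $\nabla'_\nu=\nabla_\nu$ by Corollary \ref{std}.
If $\la\nu,\ca\ra=0$ then $\cD^{sx}_{<\nu}=\cD^x_{<\nu}$ and
$\cO^{sx}_\nu=\cO^x_\nu[1]$, so $\nabla'_\nu=\nabla_\nu[1]$. If
$\la\nu,\ca\ra<0$, put $\cF=\nabla_{s\nu}=\nabla'_{s\nu}$. By (\ref{move})
we have $\Theta\cF=\nabla_\nu$ and $\Theta'\cF=\nabla'_\nu$. By (\ref{tri})
the object $\Theta'\cF$ is built from $\Theta\cF$, $\cF$ and $\cF[1]$. The
claim is proved.

Corollary \ref{std} also gives $\Delta'_{s\mu}=\Delta_{s\mu}$. Applying
$\Theta'$ we get
$$
\Hom^n_Z(\Delta_\mu,\nabla_{s\nu})=\Hom^n_Z(\Delta_{s\mu},\nabla'_\nu).
$$
The point $s\mu+x=s(\mu+sx)$ is separated from the origin by one hyperplane
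fewer than $y$. So the right hand side vanishes for $n>0$, by the claim and
the induction hypothesis. \sq

\subsection{}
\label{sil}
Fix $x$. Let $\cD^{\le0}$ consist of the objects built from the
$\nabla^x_\mu[n]$, and $\cD^{\ge0}$ of those built from the
$\Delta^x_\mu[-n]$, where $n\ge0$. Equivalently, $\cF\in\cD^{\le0}$ if
$\Hom^{>0}(\Delta^x_\mu,\cF)=0$ for all $\mu$, and dually. By Lemma
\ref{std} and the gluing of co-$t$-structures (see \cite{Bo}, \S8.2 and
\cite{AH1}, \S2) this is a bounded co-$t$-structure. The objects of its
heart $\cD^{\le0}\cap\cD^{\ge0}$ are called {\em silting}. For each $\mu$
there is one indecomposable silting object $\cE^x_\mu$ isomorphic to
$\cO^x_\mu$ modulo $\cD^x_{<\mu}$, and there are no other indecomposable
silting objects.

\Prop {\em Every $\cF\in\cD_Z$ is built from shifts of those $\cE^x_\mu$
which lie in $\cD_Z$.}

\Pf After a shift, $\cF\in\cD^{\le0}\cap\cD^{\ge0}[m]$ for some $m\ge0$. We
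use induction on $m$; for $m=0$ the object $\cF$ is silting. For $m>0$ the
co-$t$-structure gives a triangle
$$
\cF'\xrightarrow{\;u\;}\cE\xrightarrow{\;f\;}\cF
$$
with $\cE$ silting and $\cF'\in\cD^{\le0}\cap\cD^{\ge0}[m-1]$. The category
$\cD$ is Krull--Schmidt. So, after removing a summand of $\cE$ on which $f$
vanishes, we may assume that every endomorphism $e$ of $\cE$ with $fe=f$ is
invertible.

The morphism $u$ becomes invertible in $\cD/\cD_Z$. By Proposition \ref{van}
and (\ref{loc}), its inverse comes from a morphism $g:\cE\to\cF'$ in $\cD$.
The endomorphism $e=1-ug$ satisfies $fe=f$, so it is invertible. But it
vanishes in $\cD/\cD_Z$. Hence $\cE\in\cD_Z$. Then $\cF'\in\cD_Z$ too, and
the induction hypothesis applies to $\cF'$. \sq

The class $[\cE^x_\mu]$ has leading term $\pm e^\mu$ for the order $<_x$.
This gives

\Co {\em The classes $[\cE^x_\mu]$ with $\cE^x_\mu\in\cD_Z$ form a basis of
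$I_Z$. In particular, $\cE^x_\mu\in\cD_Z$ if and only if some element of
$I_Z$ has a nonzero multiple of $e^\mu$ as its leading term for $<_x$.}

\subsection{}
\label{ZA}
Let $x$ and $x'$ lie in the same alcove. They give the same
co-$t$-structure, so $\cE^x_\mu=\cE^{x'}_{\tau(\mu)}$ for a permutation
$\tau$ of $X$. This object receives a nonzero morphism from
$\Delta^x_{\tau(\mu)}=\Delta^{x'}_{\tau(\mu)}$. So $\tau(\mu)\le_x\mu$ for
all $\mu$, and $\tau$ is the identity. For an alcove $A$ we may therefore
define a closed subset of $\cN$ by
$$
Z(A)=G\cdot\supp\cE^x_0,\qquad x\in A.
$$

\Prop {\em The ideals $I_Z$ and the sets $Z(A)$ are the same over $k$ and
over $\BC$.}

\Pf By Corollary \ref{sil} it is enough to consider $I_Z$. Let $k$ have
characteristic $l$, and identify $\BC$ with $\overline{\BQ}_l$. Below
${\mathfrak o}$ is the ring of integers of a large enough finite extension
of $\BQ_l$.

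Take a graded equivariant $S$-module in characteristic zero supported on
$Z$, and choose in it a finitely generated graded equivariant
$S_{\mathfrak o}$-lattice. The reduction of this lattice has the same
character, and it is supported on $Z$ by \ref{orb}. So
$I_Z^\BC\subset I_Z^k$.

Conversely, let $\cE\in\cD_Z$ be a silting object over $k$. Present it as a
twisted complex of line bundles, computing (\ref{line}) by the normalized
cobar complex of the unipotent radical of $B$. The weight spaces of this
complex are defined over $\BZ$ and are free of finite rank. Since
$\Hom^2(\cE,\cE)=0$, the Maurer--Cartan equation for the differential of
$\cE$ can be solved modulo all powers of the maximal ideal of
${\mathfrak o}$. So $\cE$ lifts to a graded equivariant perfect complex on
$\fn_{\mathfrak o}$. Let $Y$ be its support. The set $G\cdot Y$ is closed in
$\fg_{\mathfrak o}$, as $G/B$ is proper, and its special fiber lies in $Z$.
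By \ref{orb} its generic fiber lies in $Z$ as well. The generic fiber of the
lifted complex has class $[\cE]$, so $[\cE]\in I_Z^\BC$. By Corollary
\ref{sil} such classes span $I_Z^k$. \sq

\section{From sheaves to modules.}

\subsection{}
\label{L}
For small $l$ the algebra $S$ is only a part of $H^\bullet(\cb,k)$, so one
does not have the equivalences of \cite{ABG} and \cite{AR1}. The aim of this
section is to prove the following substitute.

\Th {\em There is an exact functor $\cL:\cD\to D^b(\bB)$ with
$\cL\cO(\mu)=k_{l\mu}$ and $\cL(\cF\{1\})=\cL\cF$ which has the following
properties. Let $\cF\in\cD$ and let $V$ be a $\bB$-module.}

(i) {\em If $\Hom^\bullet(\cF,\cO(\nu))=0$ whenever $l\nu$ is a weight of
$V\otimes\Lambda^\bullet\fn^*$, then $\Hom^\bullet(\cL\cF,V)=0$.}

(ii) {\em If $\Hom^\bullet(\cO(\nu),\cF)=0$ whenever $l\nu$ is a weight of
$V\otimes\Lambda^\bullet\fn$, then $\Hom^\bullet(V,\cL\cF)=0$.}

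(iii) {\em $|\cb|_{\cL\cF}\subset\supp\cF$.}

\subsection{}
\label{dg}
Let $\Lambda$ be the exterior algebra on $\bz_+/\bz_+^2$ placed in degree
$-1$. Choose a $\bB$-equivariant resolution $C\to k$ by a commutative dg
$\bz$-algebra, free over $\bz$ and with trivial action of $\cb$, together
with an equivariant quasi-isomorphism of dg algebras
$k\otimes_\bz C\to\Lambda$. In the modular case we take the Koszul complex
$C=\bz\otimes\Lambda$. In the quantum case we take the normalized bar
resolution with the shuffle product, and the map
$[z_1|\ldots|z_m]\mapsto\frac{1}{m!}\bar z_1\wedge\ldots\wedge\bar z_m$.

Put $\ta=\ba\otimes_\bz C$. By \ref{DK} there are equivariant homomorphisms
of dg algebras
$$
\bn\longleftarrow\ta\longrightarrow\Lambda.
$$
The first is a quasi-isomorphism. The second identifies $\Lambda$ with
$\ta\otimes^L_\ba k$. The induced map
$S=\Ext^\bullet_\Lambda(k,k)\to\Ext^\bullet_{\ta}(k,k)=H^\bullet(\bn,k)$ is
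the map of \ref{def} (up to the sign of the generators).

Let $K=\Lambda\otimes S^*$ be the Koszul resolution of $k$ over $\Lambda$,
where $S^*$ is the graded dual. It is an equivariant dg
$(\Lambda,S)$-bimodule. Here and below $\bB$ acts on $S$ through the
Frobenius map. As dg $\Lambda$-modules,
\begin{equation}
\label{kos}
R\Hom_S(k,K)\cong\Lambda,\qquad K\otimes^L_Sk\cong\Lambda^*.
\end{equation}

Let $\tilde K$ be the normalized bar resolution of $K$ over $\ta$. A bounded
complex $V$ of $\bB$-modules is an equivariant $\ta$-module through
$\ta\to\bn$. Let $\cR^0V$ be the sum of the weight spaces of
$\Hom_{\ta}(\tilde K,V)$. This is a $\bB$-equivariant dg $S$-module; the
action is $(hf)(v)=\sum h_{(2)}f(\iota^{-1}(h_{(1)})v)$, where $\iota$ is
the antipode. Its degrees and weights are bounded below and its weight
spaces are finite dimensional. In particular it is locally finite over
$\bB$. Its cohomology is the $S$-module $H^\bullet(\bn,V)$.

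\subsection{}
\label{R}
The algebra $\cb$ need not act trivially on $\cR^0V$. We correct this with
the Steinberg module. For a locally finite $\bB$-module $M$ put
$$
\sigma(M)=(M\otimes\Sigma)^\cb.
$$
This is an exact functor to $B$-modules, since $\Sigma$ is injective over
$\cb$. If $\bn$ acts trivially on $M$ then $\sigma(M)=M^\cb$. Filtering $M$
by characters, we see that in general the projection of $\Sigma$ to its zero
weight space identifies $\sigma(M)$ with $\bigoplus_\nu M_{l\nu}$.

Put $\cR V=\sigma(\cR^0V)$. This is a $B$-equivariant dg $S$-module. If we
keep only the action of $T$, it is the direct summand
$\bigoplus_\nu(\cR^0V)_{l\nu}$ of $\cR^0V$. So its cohomology is the
$S$-module $H^\bullet(\cb,V)$. For a $B$-module $E$ we have
$\cR(V\otimes E^{[1]})=\cR V\otimes E$.

Let $\cD^{dg}$ be the triangulated subcategory generated by the $\cO(\mu)$
in the derived category of $B$-equivariant dg $S$-modules. Passing to the
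total degree gives a functor $\cD\to\cD^{dg}$ which preserves the spaces
$\Hom^n$ of \ref{D}.

\Lm (i) {\em Naturally in $V\in D^b(\bB)$ we have
$\Hom^\bullet(\cO(\mu),\cR V)=\Hom^\bullet_\bB(k_{l\mu},V)$.}

(ii) {\em $\cR V$ is built from the objects
$\cO(\nu)\otimes\Ext^\bullet_\ba(k,V)_{l\nu}$, each taken once. In
particular $\cR V\in\cD^{dg}$.}

\Pf (i) Let $V\to J$ be a right resolution by $\bB$-modules which are
injective over $\cb$. The augmentation $\tilde K\to k$ gives
$\bB$-equivariant quasi-isomorphisms $J^\bn\to\cR^0J\leftarrow\cR^0V$.
Applying $\sigma$, we see that $\cR V$ is isomorphic to $J^\cb$ in the
derived category of $B$-modules. Now use the Hochschild--Serre isomorphism
$R\Gamma(B,J^\cb)=R\Gamma(\bB,V)$, twisted by $-\mu$.

(ii) The $S$-module $k$ is perfect. So (\ref{kos}) gives
$$
k\otimes^L_S\cR^0V=R\Hom_{\ta}(\Lambda,V)=R\Hom_\ba(k,V).
$$
Hence the fiber of $\cG=\cR V$ at the origin has finite dimensional
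cohomology, with weight spaces $\Ext^\bullet_\ba(k,V)_{l\nu}$. Let $\nu$ be
a minimal weight of $H^\bullet(\cG)$. By minimality, both
$\Hom^\bullet(\cO(\nu),\cG)$ and the $\nu$-weight space of the cohomology of
the fiber are equal to $H^\bullet(\cG)_\nu$. So passing to the cone of
$\cO(\nu)\otimes H^\bullet(\cG)_\nu\to\cG$ removes this weight space from
the fiber. After finitely many such steps we reach zero. \sq

\subsection{}
{\bf Proof of the Theorem.} By Lemma \ref{R} (i) the functor
$V\mapsto\Hom(\cF,\cR V)$ is represented by $k_{l\mu}$ when $\cF=\cO(\mu)$.
Hence it is representable for all $\cF\in\cD^{dg}$. This defines a left
adjoint $\cL$ of $\cR$, which we compose with $\cD\to\cD^{dg}$. Property (i)
follows from Lemma \ref{R} (ii) and \ref{DK} (b). By adjunction
$\cL(\cF\otimes E)=\cL\cF\otimes E^{[1]}$.

The morphism $\cF\to\cR\cL\cF\subset\cR^0\cL\cF$ is adjoint to a natural
morphism of $X$-graded dg $\ta$-modules
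\begin{equation}
\label{res}
K\otimes^L_S\cF\longrightarrow\cL\cF,
\end{equation}
where the weights of $\cF$ are multiplied by $l$. It is an isomorphism for
line bundles, and therefore for all $\cF$.

Let us prove (iii). By (\ref{res}),
$$
\Ext^\bullet_\bn(\cL\cF,k)=\Ext^\bullet_S(\cF,\cR^0k).
$$
Let $f\in S$ be a homogeneous element vanishing on $\supp\cF$. It gives two
commuting endomorphisms of the dg $S$-module $\cR^0k$. The first, $f_1$, is
the multiplication by $f$. The second, $f_2$, is induced by
$f\in\Ext^\bullet_\bn(k,k)$. They agree on cohomology, because $f$ is
central in $H^\bullet(\bn,k)$. Since $\cF$ is built from finitely many free
modules, $f_1-f_2$ acts nilpotently on $\Ext^\bullet_S(\cF,\cR^0k)$. So does
$f_1$, by the choice of $f$. Hence $f_2$ acts nilpotently on
$\Ext^\bullet_\bn(\cL\cF,k)$. Since $\cL\cF$ is built from shifts of
characters, $f$ acts nilpotently on $\Ext^\bullet_\cb(\cL\cF,\cL\cF)$.

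It remains to prove (ii). Choose $n$ such that all weights of $V$ have
height at most $ln$. The line bundles $\cO(\mu)$ with $\hgt\mu>n$ are killed
by the functor $\Hom^\bullet(V,\cL(\cdot))$, and by the functors
$\Hom^\bullet(\cO(\nu),\cdot)$ with $\hgt\nu\le n$. So we may work in the
quotient of $\cD$ by these line bundles. In this quotient the $\cO(\nu)$
with $\hgt\nu\le n$ form an exceptional collection.

For such $\nu$ let $E_\nu\subset\Ind_T^Bk_\nu$ be the submodule spanned by
the weight spaces of height at most $n$. Put $\cJ_\nu=k\otimes E_\nu$, where
$k$ is the skyscraper at the origin. For $\hgt\mu\le n$ we have
$\Hom^\bullet(\cO(\mu),\cJ_\nu)=\Ext^\bullet_B(k_\mu,\Ind_T^Bk_\nu)$, which
is $k$ for $\mu=\nu$ and zero otherwise. So the $\cJ_\nu$ form the dual
exceptional collection. Thus in the quotient $\cF$ is built from finitely
many objects $\cJ_\nu\otimes\Hom^\bullet(\cO(\nu),\cF)$.

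It is now enough to show that $\Hom^\bullet(V,\cL\cJ_\nu)=0$ unless $l\nu$
is a weight of $V\otimes\Lambda^\bullet\fn$. We have
$\cL\cJ_\nu=\cL k\otimes E_\nu^{[1]}$. By the Koszul resolution, $\cL k$ is
built from shifts of characters $\ge0$. So by the choice of $n$ we may
replace $E_\nu$ by $\Ind_T^Bk_\nu$. Frobenius reciprocity gives
$$
\Hom^\bullet(V,\cL\cJ_\nu)=\Ext^\bullet_\bn(V,\cL k)_{-l\nu}.
$$
By (\ref{res}) and (\ref{kos}), $\cL k\cong\Lambda^*\cong R\Hom_\ba(\ta,k)$
as a graded dg $\ta$-module. So the last space is
$\Ext^\bullet_\ba(V,k)_{-l\nu}$, and \ref{DK} (b) finishes the proof. \sq

\section{Supports of tilting modules.}

\subsection{}
\label{main}
We can now prove the first main result.

\Th {\em In both cases of \ref{cases}, for every $\lambda\in X_+$ we have
$|\bu|_{Q(\lambda)}=\overline{\bO}_\lambda$.}

Fix a dominant $b\in X_\BR$ as in \ref{Phi}. For $\lambda\in X_+$ put
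$$
x_\lambda=(\lambda+\rho)/l+\epsilon b.
$$
This is a generic point of the alcove $A_\lambda$.

\subsection{}
\label{up}
\Prop {\em $|\bu|_{Q(\lambda)}\subset Z(A_\lambda)$.}

\Pf Put $x=x_\lambda$ and $\Psi\cF=R\Ind(\cL\cF\otimes k_\lambda)$. For
$\mu\in X$ put $\gamma_\mu=l\mu+\lambda$. Then $|\gamma_\mu+\rho|$ is $l$
times the level of $\mu$, and
$\Psi\cO^x_\mu=R\Ind k_{\gamma_\mu}[d(\mu+x)]$. If $\gamma_\mu+\rho$ is
regular then $d(\mu+x)=d(\gamma_\mu+\rho)$. We claim that for all
$\kappa\in X_+$, $\mu\in X$ and $n>0$
\begin{equation}
\label{exact}
\Hom^n(V(\kappa),\Psi\nabla^x_\mu)=0,\qquad
\Hom^n(\Psi\Delta^x_\mu,H^0(\kappa))=0.
\end{equation}

If $|\gamma_\mu+\rho|\le|\kappa+\rho|$, this follows from Lemma \ref{lev}
and \ref{ind} (iv).

Suppose that $|\gamma_\mu+\rho|>|\kappa+\rho|$. By Frobenius reciprocity and
\ref{ind} (ii), the two spaces in (\ref{exact}) are
$$
\Hom^n(V(\kappa)\otimes k_{-\lambda},\cL\nabla^x_\mu),\qquad
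\Hom^{n+N}(\cL\Delta^x_\mu,H^0(\kappa)\otimes k_{-2\rho-\lambda}).
$$
We apply Theorem \ref{L} (ii) to the first and Theorem \ref{L} (i) to the
second. In both cases the weights $\nu$ to be examined satisfy
$$
\gamma_\nu+\rho=\eta\pm(\rho-\theta),
$$
where $\eta$ is a weight of $V(\kappa)$ and $\theta$ is a sum of distinct
positive roots. Now $\eta$ lies in the convex hull of $W\kappa$, and
$\pm(\rho-\theta)$ lies in the convex hull of $W\rho$. Hence
$|\gamma_\nu+\rho|\le|\kappa+\rho|$, and so $\nu<_x\mu$. By Lemma \ref{std}
the hypotheses of Theorem \ref{L} hold. This proves (\ref{exact}).

By (\ref{exact}) and \ref{ind} (i), the object $Q=\Psi\cE^x_0$ is a tilting
module. By \ref{ind} (iii), its composition factors $L(\kappa)$ satisfy
$|\kappa+\rho|\le|\lambda+\rho|$. Since $x$ is dominant, $\nabla^x_0=\cO$
and $\Psi\nabla^x_0=H^0(\lambda)$. The canonical morphism
$\cE^x_0\to\nabla^x_0$ induces an isomorphism on
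$\Hom^\bullet(\Delta^x_0,\cdot)$, so its fiber lies in $\cD^{\le0}$. By
(\ref{exact}) the map $\Hom(V(\lambda),Q)\to\Hom(V(\lambda),H^0(\lambda))$
is surjective. So $\lambda$ is a maximal weight of $Q$, and $Q(\lambda)$ is
a direct summand of $Q$. The Proposition now follows from Theorem \ref{L}
(iii) and Lemma \ref{est}. \sq

\subsection{}
\label{nec}
For $g\in\BZ[X]$ let $g^{[l]}$ be obtained from $g$ by the substitution
$e^\mu\mapsto e^{l\mu}$. Let $I_Z^{[l]}\subset\BZ[X]$ be the ideal generated
by the $g^{[l]}$ with $g\in I_Z$. Any $f\in\BZ[X]$ can be written uniquely
as $\sum_\gamma e^\gamma g_\gamma^{[l]}$, where $\gamma$ runs through a
chosen set of representatives of $X/lX$. We have $f\in I_Z^{[l]}$ if and
only if all $g_\gamma$ lie in $I_Z$.

\Lm {\em If $|\bu|_M\subset Z$ then $\ch M\cdot D\in I_Z^{[l]}$.}

\Pf Write $\ch M\cdot D=\sum_\gamma e^\gamma g_\gamma^{[l]}$. By Lemma
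\ref{R} (ii) and \ref{DK} (b), $H^\bullet(\cb,M\otimes k_{-\gamma})$ is a
finitely generated graded $B$-equivariant $S$-module of class $g_\gamma$. It
is supported on $|\cb|_M\subset Z$. So $g_\gamma\in I_Z$. \sq

\subsection{}
\label{low}
\Lm {\em Let $f=\sum_\kappa m_\kappa\ch H^0(\kappa)$ be nonzero, and suppose
that $fD\in I_Z^{[l]}$. Among the $\kappa$ with $m_\kappa\ne0$ let $\lambda$
be the one with the largest $|x_\kappa|$. Then $Z(A_\lambda)\subset Z$.}

\Pf By Weyl's formula,
$$
fD=\pm e^\rho\sum_\kappa m_\kappa\sum_{w\in W}\det(w)e^{w(\kappa+\rho)}.
$$
The part of this sum with exponents in $\lambda+2\rho+lX$ is
$e^{\lambda+2\rho}g^{[l]}$ with $g\in I_Z$. If $e^\nu$ occurs in $g$ then
$l\nu+\lambda+\rho=w(\kappa+\rho)$ for some $w$ and some $\kappa$ with
$m_\kappa\ne0$. Since $b$ is dominant,
$$
|\nu+x_\lambda|=|w(\kappa+\rho)/l+\epsilon b|\le|x_\kappa|\le|x_\lambda|.
$$
So the leading term of $g$ for $<_{x_\lambda}$ is $\pm m_\lambda e^0$. Now
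apply Corollary \ref{sil}. \sq

\subsection{}
{\bf Proof of the Theorem.} Apply Lemmas \ref{nec} and \ref{low} to
$f=\ch Q(\lambda)$ and $Z=|\bu|_{Q(\lambda)}$. Together with Proposition
\ref{up} they give
\begin{equation}
\label{eq}
|\bu|_{Q(\lambda)}=Z(A_\lambda).
\end{equation}
By Proposition \ref{ZA}, the set $Z(A)$ depends only on the alcove $A$, and
not on $k$ or $l$. Let $A$ be a dominant alcove and let $l'>h$ be a prime.
There is $\lambda'\in X_+$ with $(\lambda'+\rho)/l'\in A$. Compare
(\ref{eq}) for $\lambda'$, in the quantum case of order $l'$, with Theorem
\ref{Bez}. We get $Z(A)=\overline{\bO}_A$, and (\ref{eq}) becomes the
required equality. \sq

\section{Applications.}

\subsection{}
\label{char}
The second main result shows that the condition of Lemma \ref{nec} is the
only linear restriction on the characters of modules with support in $Z$.

\Th {\em In both cases of \ref{cases}, the following conditions on
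$f\in\BZ[X]^W$ are equivalent.}

(i) {\em $f$ is an integral combination of characters of modules $M$ with
$|\bu|_M\subset Z$.}

(ii) {\em $fD\in I_Z^{[l]}$.}

(iii) {\em $f$ is an integral combination of the characters $\ch Q(\lambda)$
with $\bO_\lambda\subset Z$.}

\Pf Theorem \ref{main} shows that (iii) implies (i), and Lemma \ref{nec}
shows that (i) implies (ii). Assume (ii) with $f\ne0$, and choose $\lambda$
as in Lemma \ref{low}. Then $\overline{\bO}_\lambda=Z(A_\lambda)\subset Z$.
So $f-m_\lambda\ch Q(\lambda)$ satisfies (ii) again, and it involves only
weights $\kappa$ with $|x_\kappa|<|x_\lambda|$. We get (iii) by
induction. \sq

\subsection{}
\label{comp}
By Proposition \ref{ZA}, condition (ii) is the same in the modular and the
quantum case. Hence

\Co {\em Let $l$ be an odd good prime. For any $Z$, the characters of the
$Q(\lambda)$ with $\bO_\lambda\subset Z$ span the same subgroup of $\BZ[X]$
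in characteristic $l$ as for the quantum group at an $l$-th root of unity.}

In particular, when a tilting module $Q(\lambda)$ is lifted from
characteristic $l$ to the quantum group, all its summands $Q(\mu)$ satisfy
$\bO_\mu\subset\overline{\bO}_\lambda$.

\subsection{}
\label{dim}
Let us see how Theorem 4.1 of \cite{O1} follows from condition (ii) of
Theorem \ref{char}. Suppose that $Z=|\bu|_M$ has codimension $2a$ in $\cN$.
Then $Z\cap\fn$ has codimension $a$ in $\fn$, see \cite{Sp}. Substitute
$e^\mu\mapsto t^{\hgt\mu}$. By the theory of Hilbert series, the elements of
$I_Z$ become divisible by $(1-t)^a$. So the image of $\ch M\cdot D$ in
$\BZ[t^{\pm1/2}]$ is divisible by $(1-t^l)^a$. After division by $(1-t)^N$
it is still divisible by $(1+t+\ldots+t^{l-1})^a$. Setting $t^{1/2}=1$ we
find that $l^a$ divides $\dim M\cdot\prod_{\beta\in R_+}\hgt\beta$.

Let $2a(\bO)$ denote the codimension of an orbit $\bO$ in $\cN$. The next
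statement is the modular form of Conjecture 2 in \cite{O1}, 3.6, with the
support variety determined, and of the main result of \cite{O2}.

\Co {\em Consider the modular case. If $l\ge h$ then $\dim Q(\lambda)$ is
divisible by $l^{a(\bO_\lambda)}$ for all $\lambda\in X_+$. If $l>h$ then
for every orbit $\bO$ there is $\lambda$ with $\bO_\lambda=\bO$ such that
$\dim Q(\lambda)$ is not divisible by $l^{a(\bO)+1}$.}

\Pf All positive roots have height less than $h$. So the first assertion
follows from Theorem \ref{main} and the divisibility above.

For a prime $l>h$, the main result of \cite{O2} gives a quantum tilting
module in the tensor ideal of the cell of $\bO$ whose dimension is not
divisible by $l^{a(\bO)+1}$. Its support lies in $\overline{\bO}$. By
Corollary \ref{comp} its dimension is an integral combination of the
dimensions of modular tilting modules $Q(\lambda)$ with
$\bO_\lambda\subset\overline{\bO}$. Those with $\bO_\lambda\ne\bO$ are
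divisible by $l^{a(\bO)+1}$, by the first assertion. So one of the remaining
dimensions is not. \sq

\begin{thebibliography}{BNPP}

\bibitem[ABG]{ABG} S.Arkhipov, R.Bezrukavnikov, V.Ginzburg, {\em Quantum
groups, the loop Grassmannian, and the Springer resolution,} J. Amer. Math.
Soc. {\bf 17} (2004), 595-678.

\bibitem[AH1]{AH1} P.N.Achar, W.Hardesty, {\em Co-$t$-structures on derived
categories of coherent sheaves and the cohomology of tilting modules,}
arXiv:2012.06098.

\bibitem[AH2]{AH2} P.N.Achar, W.Hardesty, {\em Silting complexes of coherent
sheaves and the Humphreys conjecture,} Duke Math. J. {\bf 173} (2024);
arXiv:2106.04268.

\bibitem[AHR]{AHR} P.N.Achar, W.Hardesty, S.Riche, {\em On the Humphreys
conjecture on support varieties of tilting modules,} Transform. Groups
{\bf 24} (2019), 597-657.

\bibitem[AR1]{AR1} P.N.Achar, S.Riche, {\em Reductive groups, the loop
Grassmannian, and the Springer resolution,} Invent. Math. {\bf 214} (2018),
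289-436.

\bibitem[AR2]{AR2} P.N.Achar, S.Riche, {\em Tilting modules for reductive
algebraic groups: characters and support varieties,} arXiv:2511.05063.

\bibitem[An]{An} H.H.Andersen, {\em The strong linkage principle for quantum
groups at roots of 1,} J. Algebra {\bf 260} (2003), 2-15.

\bibitem[APW]{APW} H.H.Andersen, P.Polo, K.Wen, {\em Representations of
quantum algebras,} Invent. Math. {\bf 104} (1991), 1-59.

\bibitem[BNPP]{BNPP} C.P.Bendel, D.K.Nakano, B.J.Parshall, C.Pillen, {\em
Cohomology for quantum groups via the geometry of the nullcone,} Mem. Amer.
Math. Soc. {\bf 229} (2014), no. 1077.

\bibitem[Be]{Be} R.Bezrukavnikov, {\em Cohomology of tilting modules over
quantum groups and $t$-structures on derived categories of coherent
sheaves,} Invent. Math. {\bf 166} (2006), 327-357.

\bibitem[BMR]{BMR} R.Bezrukavnikov, I.Mirkovi\'c, D.Rumynin, {\em Singular
localization and intertwining functors for reductive Lie algebras in prime
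characteristic,} Nagoya Math. J. {\bf 184} (2006), 1-55.

\bibitem[Bo]{Bo} M.V.Bondarko, {\em Weight structures vs. $t$-structures;
weight filtrations, spectral sequences, and complexes (for motives and in
general),} J. K-Theory {\bf 6} (2010), 387-504.

\bibitem[C]{C} B.J.Cooper, {\em On the support varieties of tilting
modules,} J. Pure Appl. Algebra {\bf 214} (2010), 1907-1921.

\bibitem[DK]{DK} C.De Concini, V.G.Kac, {\em Representations of quantum
groups at roots of 1,} Progr. Math. {\bf 92}, Birkh\"auser (1990), 471-506.

\bibitem[DKP]{DKP} C.De Concini, V.G.Kac, C.Procesi, {\em Quantum coadjoint
action,} J. Amer. Math. Soc. {\bf 5} (1992), 151-189.

\bibitem[FP]{FP} E.M.Friedlander, B.J.Parshall, {\em Support varieties for
restricted Lie algebras,} Invent. Math. {\bf 86} (1986), 553-562.

\bibitem[GK]{GK} V.Ginzburg, S.Kumar, {\em Cohomology of quantum groups at
roots of unity,} Duke Math. J. {\bf 69} (1993), 179-198.

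\bibitem[Ha]{Ha} W.D.Hardesty, {\em On support varieties and the Humphreys
conjecture in type $A$,} Adv. Math. {\bf 329} (2018), 392-421.

\bibitem[H]{H} J.E.Humphreys, {\em Comparing modular representations of
semisimple groups and their Lie algebras,} Modular Interfaces, ed. V.Chari
and I.Penkov, International Press (1997).

\bibitem[IY]{IY} O.Iyama, D.Yang, {\em Silting reduction and Calabi--Yau
reduction of triangulated categories,} Trans. Amer. Math. Soc. {\bf 370}
(2018), 7861-7898.

\bibitem[J]{J} J.C.Jantzen, {\em Representations of algebraic groups,}
second edition, Amer. Math. Soc., Providence (2003).

\bibitem[Lu]{Lu} G.Lusztig, {\em Cells in affine Weyl groups IV,} J. Fac.
Sci. Univ. Tokyo, IA {\bf 36} (1989), 297-328.

\bibitem[NPV]{NPV} D.K.Nakano, B.J.Parshall, D.C.Vella, {\em Support
varieties for algebraic groups,} J. Reine Angew. Math. {\bf 547} (2002),
15-49.

\bibitem[O1]{O1} V.Ostrik, {\em Support varieties for quantum groups,}
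Funct. Anal. Appl. {\bf 32} (1998); arXiv:q-alg/9711008.

\bibitem[O2]{O2} V.Ostrik, {\em Dimensions of quantized tilting modules,}
Mosc. Math. J. {\bf 1} (2001); arXiv:math/9902093.

\bibitem[Pr]{Pr} A.Premet, {\em Nilpotent orbits in good characteristic and
the Kempf--Rousseau theory,} J. Algebra {\bf 260} (2003), 338-366.

\bibitem[Ri]{Ri} S.Riche, {\em Geometric braid group action on derived
categories of coherent sheaves,} Represent. Theory {\bf 12} (2008), 131-169.

\bibitem[Sp]{Sp} N.Spaltenstein, {\em Classes unipotentes et sous-groupes de
Borel,} Lect. Notes in Math. {\bf 946}, Springer-Verlag (1982).

\end{thebibliography}
\end{document}
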